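\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}\par\nobreak\noindent}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\begin{document}

\title[The defocusing modified fractional KdV equation]
{Global well-posedness of the initial value problem
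for the defocusing modified fractional KdV equation
in the energy-subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing modified fractional Korteweg--de Vries equation
$\p_tu+\p_x(|D|^{\alpha}u+u^3)=0$ on the real line.
Klein, Saut and Wang predicted that its solutions are global whenever the
energy is subcritical, that is, for $\alpha>1/2$.
For large data this was known for $\alpha\geqslant1$.
We prove global well-posedness in $H^s$, $s>3/2$, for all $1/2<\alpha<1$,
with no smallness or decay assumption, and we bound the growth of the
$H^s$-norm by a power of time.
The proof is an energy method whose weights are primitives of
corrected mass densities of the solution itself.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}
We study the initial value problem for the defocusing modified fractional
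Korteweg--de Vries (KdV) equation
\begin{alignat}{2}
\p_tu+\p_x\left(|D|^{\alpha}u+u^3\right)&=0
&\quad&\text{in}\quad\RR\times\RR,
\label{eq:pde}\\
u(0,x)&=u_0(x)
&\quad&\text{in}\quad\RR,
\label{eq:data}
\end{alignat}
where $u=u(t,x)$ is real-valued, $D=-i\p_x$, and $\alpha>0$.
Smooth solutions conserve the mass and the energy
\begin{equation}
\int_{\RR}u^2\,dx,
\qquad
\int_{\RR}\left(\frac12\bigl||D|^{\alpha/2}u\bigr|^2+\frac14u^4\right)dx,
\label{eq:cons}
\end{equation}
and so they stay bounded in $H^{\alpha/2}$.
The scaling $u\mapsto\la^{\alpha/2}u(\la^{1+\alpha}t,\la x)$ preserves
\eqref{eq:pde} and the norm of $\dot H^{(1-\alpha)/2}$.
Hence the mass is supercritical for $\alpha<1$, and the energy is subcritical
exactly for $\alpha>1/2$.

Klein, Saut and Wang \cite{KSW} predicted global existence in the whole
energy-subcritical range. For $1\leqslant\alpha\leqslant2$ it follows from
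local well-posedness in the energy space. No such local theory is available
for $\alpha<1$. We prove that \eqref{eq:pde}-\eqref{eq:data} is nevertheless
globally well-posed in $H^s$, $s>3/2$, for every $\alpha\in(1/2,1)$
(Theorem~\ref{theorem:main}).

The starting point is the gauge transformation that Onodera \cite{Onodera}
used to solve fourth-order dispersive systems locally in time.
It inserts into the energy the bounded increasing weight
$\int_{-\infty}^x|Q|^2dy$ formed from the solution $Q$, and it yields a
smoothing effect without decay or smallness of the data.
We form such a weight from each frequency block of $u$, after adding a quartic
correction in the manner of Ifrim and Tataru \cite{IT1,IT3}.
This controls high Sobolev norms on a time interval whose length depends
only on the conserved quantities.

Scattering is also predicted in \cite{KSW}. We do not prove it, and we do not
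treat the energy-critical exponent $\alpha=1/2$ or uniqueness in the
energy space.

Section~\ref{section:background} recalls earlier work on \eqref{eq:pde}.
Section~\ref{section:main} contains the theorem and compares it with that work,
and Section~\ref{section:idea} explains the method.
The proof occupies Sections~\ref{section:laws}-\ref{section:proof}.
The classical local theory is recalled in the Appendix.

\section*{Notation}
We write $A\lesssim B$ for $A\leqslant CB$, and $A\sim B$ for
$A\lesssim B\lesssim A$. We set $H^{\infty}=\bigcap_sH^s(\RR)$ and
$g^h(t,x)=g(t,x+h)$. The integral $\iint$ and the norms $L^p$ are taken over
$[0,T]\times\RR$. Norms in one variable carry a subscript $t$ or $x$.

The letters $\la,\mu,\nu,\rho$ denote dyadic numbers $1,2,4,\ldots$.
Fix a smooth even function $\varphi$ with $0\leqslant\varphi\leqslant1$,
equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and put
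$\psi(\xi)=\varphi(\xi)-\varphi(2\xi)$. We set
$$
u_{\leqslant\la}=\varphi(D/\la)u,\qquad u_1=u_{\leqslant1},\qquad
u_{\la}=\psi(D/\la)u\quad(\la\geqslant2),
$$
with the convention that $u_{\leqslant\tau}=0$ for $\tau<1$. Further,
$$
\ep_{\la}=\la^{1/2-\alpha},\qquad \omega(\xi)=\xi|\xi|^{\alpha},
$$
\begin{equation}
c(\xi_1,\xi_2)=\frac{\omega(\xi_1)+\omega(\xi_2)}{\xi_1+\xi_2}
=\int_0^1\omega'\bigl(\xi_1-\theta(\xi_1+\xi_2)\bigr)\,d\theta .
\label{eq:c}
\end{equation}
For $\xi\in\RR^k$ we write $\sigma=\sum_j\xi_j$ and
$\Omega=\sum_j\omega(\xi_j)$. A symbol $m$ on $\RR^k$ defines the function
$$
\Lambda(m)(t,x)=(2\pi)^{-k}\int_{\RR^k}e^{ix\sigma}m(\xi)
\prod_{j=1}^k\widehat u(t,\xi_j)\,d\xi ,
$$
which does not change when $m$ is symmetrized.

Let $\cW$ be the Banach algebra of functions
$m(\xi)=\int e^{iy\cdot\xi}d\kappa(y)$, where $\kappa$ is a finite complex
measure, normed by the total variation of $\kappa$. For such $m$ we have
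$\Lambda(m)=\int\prod_ju^{y_j}\,d\kappa(y)$.
We use three standard facts.
\begin{enumerate}
\item[(W1)] Composition with an affine map does not increase the norm in $\cW$.
For $m$ supported in a fixed ball of $\RR^k$,
$\|m\|_{\cW}\lesssim\|m\|_{C^{k+1}}$.
\item[(W2)] If $m\in C_c^{\infty}$ vanishes on an affine subspace $V$, then
$\|m\,\varphi(\dist(\cdot,V)/\eta)\|_{\cW}=O(\eta)$ as $\eta\downarrow0$.
This follows from (W1) by rescaling the variables normal to $V$.
\item[(W3)] (Wiener's lemma.) If $m\in\cW$ and $m(\xi^0)\ne0$, then $1/m$
agrees near $\xi^0$ with an element of $\cW$.
\end{enumerate}

\section{Background of \eqref{eq:pde}}
\label{section:background}
Earlier results fall into three groups.

First, \eqref{eq:pde} is the defocusing modified KdV equation for $\alpha=2$
and the defocusing modified Benjamin--Ono equation for $\alpha=1$.
It is locally well-posed in $H^s$ for $s\geqslant(3-\alpha)/4$, by
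Kenig, Ponce and Vega \cite{KPV} for $\alpha=2$, by Guo \cite{Guo} for
$1<\alpha<2$, and by Kenig and Takaoka \cite{KT} for $\alpha=1$.
In these cases the local theory reaches the energy space, and
\eqref{eq:cons} gives global solutions.
Recent work on the dispersion-generalized Benjamin--Ono family includes
\cite{BCS} on global well-posedness for the modified equations, and
\cite{CLS} on scattering for higher defocusing powers.

Second, let $0<\alpha<1$. The energy method gives local well-posedness for
$s>3/2$, without any use of the dispersion (see \cite{Saut} and
Proposition~\ref{prop:local}).
Saut and Wang \cite{SW} obtained global existence and modified scattering for
data that are small, smooth and spatially localized.
Large solutions were computed numerically in \cite{KSW}.
The picture proposed there for the defocusing equation is global existence
and scattering when the energy is subcritical, and finite time blow-up when it
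is supercritical.

Third, for the equation with $u^2$ in place of $u^3$, the competition between
weak dispersion and nonlinearity was examined by Klein and Saut \cite{KS}.
Molinet, Pilod and Vento proved global well-posedness for $\alpha>6/7$ in
\cite{MPV1} and lowered this threshold in \cite{MPV2}.
These results lie in the mass-subcritical range of the quadratic equation, and
they rest on estimates at low regularity over short times.

\section{Main theorem}
\label{section:main}
\begin{theorem}
\label{theorem:main}
Let $1/2<\alpha<1$ and $s>3/2$.
\begin{enumerate}
\item[(i)] (Global existence and uniqueness.)
For every real-valued $u_0\in H^s(\RR)$, the problem
\eqref{eq:pde}-\eqref{eq:data} has a unique solution $u\in C(\RR;H^s(\RR))$.
If $u_0\in H^{\infty}$, then $u\in C(\RR;H^{\infty})$.
\item[(ii)] (Continuous dependence.)
For every $T>0$, the map $u_0\mapsto u$ is continuous from $H^s$ to
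$C([-T,T];H^s)$.
\item[(iii)] (Polynomial bound.)
There is a constant $C$, depending only on $\alpha$, $s$ and an upper bound for
$\|u_0\|_{H^{\alpha/2}}$, such that
\begin{equation}
\|u(t)\|_{H^s}\leqslant
C\left(\|u_0\|_{H^s}+(1+|t|)^{\frac{2s-\alpha}{4\alpha-2}}\right)
\qquad(t\in\RR).
\label{eq:growth}
\end{equation}
\end{enumerate}
\end{theorem}

We compare the theorem with what was known.

First, it proves the global existence predicted in \cite{KSW} for all the
energy-subcritical exponents below $1$. We know of no earlier global
regularity result for large solutions of \eqref{eq:pde} with any $\alpha<1$.

Second, it does not come from a local theory in the energy space.
The threshold $(3-\alpha)/4$ of \cite{Guo,KPV,KT} lies above $\alpha/2$ as soon
as $\alpha<1$, so even an extension of those results would not suffice.

Third, the closest work in method is that of Ifrim and Tataru \cite{IT1,IT3}.
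They construct global solutions of defocusing cubic Schr\"odinger flows with
phase rotation symmetry, for data that are small but not localized.
Equation \eqref{eq:pde} has no phase rotation symmetry, and here the data are
arbitrarily large.

\begin{remark}
The defocusing sign is used twice. It makes the energy coercive, and it gives
the sextic term in Section~\ref{section:L6} the same sign as the quartic term.
Our proof therefore does not cover the focusing equation, even for solutions
that are bounded in $H^{\alpha/2}$.
\end{remark}

\section{Idea of the proof of Theorem~\ref{theorem:main}}
\label{section:idea}
This section is informal and is not used in the proofs.

In \cite{Onodera}, which builds on \cite{CO}, the derivative $\p_x^mQ$ is
replaced by $\p_x^mQ+iL\Phi\,\p_x^{m-1}Q$, where $L$ is a constant and
$\Phi=\int_{-\infty}^x|Q|^2dy$. The main effect on the energy is to add the
integral of $\Phi$ against the momentum density of $\p_x^{m-1}Q$.
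The dispersion differentiates $\Phi$ and produces a term of one sign which
carries the factor $|Q|^2$, as the dangerous nonlinear terms do.
The mechanism needs only two balance laws: if a density $\tM$ has flux $\tF$
and a density $M$ has flux $F$, then
\begin{equation}
\frac{d}{dt}\int\Phi M\,dx=\int(\tM F-\tF M)\,dx+\text{source terms},
\qquad \Phi=\int_{-\infty}^x\tM\,dy .
\label{eq:idea}
\end{equation}
In this form it is the one-dimensional interaction Morawetz identity.
See \cite{CKSTT2,PV,Tao}, and the div-curl lemma of Wang and Zhou \cite{WZ},
who used it to prove a global regularity theorem for large data.

After rescaling to frequency one, the block $u_{\la}$ has size $\ep_{\la}$,
which is small for large $\la$ because $\alpha>1/2$.
The unit time interval, however, acquires the length
$\ep_{\la}^{-2(1+\alpha)/(2\alpha-1)}$, and the exponent is unbounded as
$\alpha\downarrow1/2$. So we need estimates at high frequency that do not depend
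on the length of the time interval. We get them in three steps.

In Section~\ref{section:laws} we add a quartic term to the mass density of
$u_{\la}$, as in \cite{CKSTT1,IT1}. All four-wave resonances of $\omega$ are
trivial, so the entire quartic source can be removed. The remaining source is
of the type $\la^{1-\alpha}u_{\leqslant\la}^4u_{\la}^2$. Our aim is then
\begin{equation}
\iint u_{\leqslant\la}^4u_{\la}^2\lesssim
\la^{-\alpha}\sup_t\|u_{\la}\|_{L_x^2}^2,
\label{eq:aim}
\end{equation}
for this shows that the relative change of $\|u_{\la}\|_{L^2_x}^2$ is
$O(\ep_{\la}^2)$.

In Section~\ref{section:weight} we form $\Phi$ from a block $u_{\mu}$ with
$\mu\ll\la$. The two blocks have different group velocities, and
\eqref{eq:idea} bounds $\iint u_{\mu}^2u_{\la}^2$. This gives the
low-frequency part of \eqref{eq:aim}, however large the low frequencies are.

In Section~\ref{section:L6} we form $\Phi$ from $u_{\la}$ itself and pair it with
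the momentum density, as the gauge transformation does. The sextic part of
\eqref{eq:idea} then controls $\iint u_{\la}^6$. The use of corrected densities
and of the defocusing sign to obtain an $L^6$ bound is due to \cite{IT1}.
The quartic part turns out to be nonnegative for $0<\alpha<1$, because
$\omega'$ is operator monotone on $(0,\infty)$ in the sense of L\"owner
\cite{Loewner}.

\section{Corrected local conservation laws}
\label{section:laws}
From now on $1/2<\alpha<1$, and $r>1/4$ is a fixed Sobolev index.
Let $u\in C([0,T];H^{\infty})$ be a real solution of \eqref{eq:pde} with
\begin{equation}
\sup_{t\in[0,T]}\|u(t)\|_{H^{\alpha/2}}\leqslant E .
\label{eq:E}
\end{equation}
Constants may depend on $\alpha,r,E$ and on fixed symbols. They do not depend
otherwise on $u$, nor on $T$, on dyadic parameters or on translations.
Bernstein's inequality gives
\begin{equation}
\|u_{\la}\|_{L_t^{\infty}L_x^2}^2\lesssim\la^{-\alpha},
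\qquad
\|u_{\la}\|_{L^{\infty}}^2+\|u_{\leqslant\la}\|_{L^{\infty}}^2
\lesssim\la^{1-\alpha}=\ep_{\la}^2\la^{\alpha}.
\label{eq:bern}
\end{equation}
The quantities to be estimated are
\begin{alignat*}{2}
N_{\la}&=\|u_{\la}\|_{L_t^{\infty}L_x^2}^2,
&\qquad S_{\la}&=\iint u_{\la}^6,\\
Z_{\la}&=\sup_{h\in\RR}\iint(u^h_{\leqslant\la/512})^4u_{\la}^2,
&\qquad Y_{\la}&=S_{\la}+Z_{\la}.
\end{alignat*}
They decay faster than any power of $\la$, since $u$ is smooth.
For a nonnegative sequence $(a_{\la})$ we define the envelope
$$
a^*_{\la}=\sum_{\nu}\min\left\{(\nu/\la)^{1/2},(\nu/\la)^{2r+2}\right\}a_{\nu}.
$$
Summing geometric series, we see that
\begin{equation}
\sup_{\la}\la^{\gamma}a^*_{\la}\lesssim\sup_{\la}\la^{\gamma}a_{\la},
\quad
\sum_{\la}\la^{\gamma}a^*_{\la}\lesssim\sum_{\la}\la^{\gamma}a_{\la}
\qquad(\tfrac12<\gamma<2r+2).
\label{eq:env}
\end{equation}
This applies to $\gamma=\alpha$, $2\alpha$, $2r$ and $2r+\alpha$.
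In particular,
\begin{equation}
N^*_{\la}\lesssim\la^{-\alpha}.
\label{eq:Nstar}
\end{equation}

We write $m\in\cS^k_{\nu}$ if $m$ is a symbol on $\RR^k$ with
$\|m\|_{\cW}\leqslant C$ such that, on its support, all $|\xi_j|$ are at most
$C\nu$ and at least two of them are at least $\nu/C$.
For a family of symbols, $C$ is understood to be uniform.
Any function $\Lambda(m)$ with $m\in\cS^k_{\nu}$ is denoted by $\cQ^k_{\nu}$.
This notation is invariant under translations in $x$, and
$\cQ^k_{\nu}\cQ^l_{\nu'}=\cQ^{k+l}_{\max\{\nu,\nu'\}}$.

A symbol $m\in C_c^{\infty}(\RR^2)$ is called \emph{admissible} if it is
supported in $I\times(-I)$, where $I=[\beta,3\beta/2]$ for some $\beta>0$.
The result of this section is the following.

\begin{proposition}
\label{prop:law}
Let $m$ be admissible. There are symmetric symbols
$b_{\nu},f_{\nu}\in\cS^4_{\nu}$, smooth on $(\RR\setminus\{0\})^4$, with the
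following properties. Put $b=\sum_{\nu}\nu^{-\alpha}b_{\nu}$,
$f=\sum_{\nu}f_{\nu}$ and
\begin{alignat*}{2}
M^{(2)}&=\Lambda(m(\cdot/\la)),&\qquad
F^{(2)}&=\la^{\alpha}\Lambda((cm)(\cdot/\la)),\\
M^{(4)}&=\la^{-\alpha}\Lambda(b(\cdot/\la)),&\qquad
F^{(4)}&=\Lambda(f(\cdot/\la)).
\end{alignat*}
Then $M=M^{(2)}+M^{(4)}$ and $F=F^{(2)}+F^{(4)}$ satisfy $\p_tM+\p_xF=R$, where
\begin{equation}
\|M^{(2)}\|_{L_t^{\infty}L_x^1}\lesssim N^*_{\la},\quad
\|M^{(4)}\|_{L_t^{\infty}L_x^1}\lesssim\ep_{\la}^2N^*_{\la},\quad
\|R\|_{L^1}\lesssim\la^{1-\alpha}Y^*_{\la}.
\label{eq:lawbounds}
\end{equation}
Moreover, if $a(\zeta)=m(\zeta,-\zeta)$, then for $\zeta>0$
\begin{equation}
4\bigl(f-\omega'(\zeta)b\bigr)(\zeta,\zeta,-\zeta,-\zeta)
=3a(\zeta)+\zeta a'(\zeta).
\label{eq:diag}
\end{equation}
\end{proposition}

We call $(M,F,R)$ the \emph{law of $m$ at frequency $\la$}. Its terms have
the form
\begin{equation}
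\begin{aligned}
M^{(2)}&=\cQ^2_{\la},&\qquad F^{(2)}&=\la^{\alpha}\cQ^2_{\la},\\
M^{(4)}&=\sum_{\nu\geqslant\la}\nu^{-\alpha}\cQ^4_{\nu},&\qquad
F^{(4)}&=\sum_{\nu\geqslant\la}\cQ^4_{\nu}.
\end{aligned}
\label{eq:form}
\end{equation}
The proof rests on two lemmas.

\begin{lemma}
\label{lemma:forms}
If $\nu\geqslant\la$ and $\nu\geqslant\nu'$, then
\begin{align}
\|\cQ^2_{\nu}\|_{L_t^{\infty}L_x^1}
+\nu^{\alpha-1}\|\cQ^4_{\nu}\|_{L_t^{\infty}L_x^1}
&\lesssim(\la/\nu)^{1/2}N^*_{\la},
\label{eq:Q24}\\
\|\cQ^6_{\nu}\|_{L^1}
+(\nu')^{\alpha-1}\|\cQ^4_{\nu}\cQ^4_{\nu'}\|_{L^1}
&\lesssim(\la/\nu)^{1/2}Y^*_{\la}.
\label{eq:Q68}
\end{align}
\end{lemma}

\begin{proof}
Let $K$ be a large dyadic constant. In $\cQ^k_{\nu}$ we may replace each $u$ by
$$
u_{\leqslant K\nu}=u_{\leqslant\nu/K}+\sum_{\nu/K<\rho\leqslant K\nu}u_{\rho}.
$$
By the support condition, every nonzero term of the expansion has at least two
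factors $u_{\rho}$. Each of the other factors is the convolution of
$u_{\leqslant2K\nu}$ with a kernel bounded in $L^1_x$.
The inequality of arithmetic and geometric means therefore gives
\begin{equation}
|\cQ^k_{\nu}|\leqslant\sum_{\rho\sim\nu}\int
|u_{\rho}^{y_1}|^2\,|u_{\leqslant2K\nu}^{y_2}|^{k-2}\,d\kappa(y),
\label{eq:pointwise}
\end{equation}
where $\kappa$ is a positive measure of bounded mass.

Next, for $\mu\lesssim\rho$,
\begin{equation}
\sup_h\iint(u^h_{\leqslant\mu})^4u_{\rho}^2\lesssim
\begin{cases}
Z_{\rho}&\text{if }\mu\leqslant\rho/512,\\
\sum_{\rho'\sim\rho}Y_{\rho'}&\text{otherwise}.
\end{cases}
\label{eq:basic}
\end{equation}
In the first case, $u_{\leqslant\mu}$ is the convolution of
$u_{\leqslant\rho/512}$ with a measure of bounded variation.
In the second, it is the sum of $u_{\leqslant\rho/512}$ and boundedly many
$u_{\rho'}$, and H\"older's inequality applies.

Finally, $\sum_{\rho\sim\nu}a_{\rho}\lesssim(\la/\nu)^{1/2}a^*_{\la}$ for
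$\nu\geqslant\la$. Thus \eqref{eq:Q24} follows from \eqref{eq:pointwise} and
\eqref{eq:bern}, and the bound for $\cQ^6_{\nu}$ follows from
\eqref{eq:pointwise} and \eqref{eq:basic}.
For the product, apply \eqref{eq:pointwise} to both factors, estimate
$|u_{\rho}|^2$ in $\cQ^4_{\nu'}$ by $C(\nu')^{1-\alpha}$, and use the
Cauchy--Schwarz inequality and \eqref{eq:basic}.
\end{proof}

For an admissible $m$ we define
\begin{equation}
\begin{aligned}
G(\zeta,\tau)&=\tfrac14(\tau-\zeta)
\bigl\{m(\zeta,\tau-\zeta)+m(\tau-\zeta,\zeta)\bigr\},\\
q(\xi)&=\sum_{j=1}^4G(\xi_j,\sigma)\qquad(\xi\in\RR^4).
\end{aligned}
\label{eq:q}
\end{equation}
The function $G(\cdot,0)$ is odd, and $G$ is supported where $|\zeta|\in I$ and
$|\tau|\leqslant\beta/2$.

\begin{lemma}
\label{lemma:division}
There are symmetric $b_{\nu},f_{\nu}\in\cS^4_{\nu}$, smooth on
$(\RR\setminus\{0\})^4$, such that $b=\sum\nu^{-\alpha}b_{\nu}$ and
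$f=\sum f_{\nu}$ satisfy
\begin{equation}
q+\Omega b=\sigma f\quad\text{on }\RR^4.
\label{eq:division}
\end{equation}
\end{lemma}

\begin{proof}
Since $q,\Omega,\sigma$ are symmetric, we can symmetrize at the end.
By linearity we can also split $q$ by a partition of unity.
On $\supp q$ one variable has modulus at least $\beta$ and
$|\sigma|\leqslant\beta/2$, so a second variable has modulus at least $\beta/6$.

\step{The resonant set:}
We claim that if $\sigma=\Omega=0$, then $\xi$ is a permutation of
$(\zeta,-\zeta,\zeta',-\zeta')$ with $\zeta,\zeta'\geqslant0$.
If three entries were positive, or three negative, then $\sigma=0$ and the strict
superadditivity of $\omega$ on $(0,\infty)$ would give $\Omega\ne0$.
So the entries are $k_1,k_2,-k_3,-k_4$ with $k_j\geqslant0$,
$k_1+k_2=k_3+k_4$ and
$\omega(k_1)+\omega(k_2)=\omega(k_3)+\omega(k_4)$.
Strict convexity of $\omega$ on $[0,\infty)$ gives
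$\{k_1,k_2\}=\{k_3,k_4\}$, as claimed.

\step{Compactly supported pieces:}
A dyadic decomposition near the origin shows that $\omega$ and $\omega'$ agree on
each compact set with elements of $\cW$. By (W1) and \eqref{eq:c}, so do $\Omega$
and $c$. Both are smooth where none of their arguments vanishes.
We solve \eqref{eq:division} near an arbitrary point $\xi^0\in\supp q$,
using (W3) for each quotient.

If $\sigma(\xi^0)\ne0$, take $b=0$ and $f=q/\sigma$.
If $\Omega(\xi^0)\ne0$, take $b=-q/\Omega$ and $f=0$.
Otherwise we may assume $\xi^0=(\zeta,-\zeta,\zeta',-\zeta')$. Put
$$
s_1=\xi_1+\xi_2,\quad s_2=\xi_3+\xi_4,\quad
c_1=c(\xi_1,\xi_2),\quad c_2=c(\xi_3,\xi_4),
$$
so that $\sigma=s_1+s_2$ and $\Omega=s_1c_1+s_2c_2$.
As $G(\cdot,0)$ is odd, $q$ vanishes when $s_1=s_2=0$.
Hence $q=s_1q_1+s_2q_2$ with smooth $q_1,q_2$.
If $\zeta\ne\zeta'$, then
$c_1-c_2=\omega'(\zeta)-\omega'(\zeta')\ne0$ at $\xi^0$, and we take
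\begin{equation}
b=\frac{q_2-q_1}{c_1-c_2},\qquad f=q_1+c_1b=q_2+c_2b .
\label{eq:bf}
\end{equation}
In the remaining case $\zeta=\zeta'>0$. Put $s_3=\xi_1+\xi_4$.
For an odd function $g$ that is smooth near $\zeta$, we have on
$\{\sigma=0\}$, near $\xi^0$,
$$
\sum_{j=1}^4g(\xi_j)=s_1s_3\,H_g,\qquad
H_g=\int_0^1\!\!\int_0^1g''(\xi_1-\theta s_1-\theta's_3)\,d\theta\,d\theta'.
$$
Since $\omega''(\zeta)>0$, the function $b=-H_{G(\cdot,0)}/H_{\omega}$ is smooth
near $\xi^0$. Then $q+\Omega b$ is smooth and vanishes on $\{\sigma=0\}$,
so it equals $\sigma f$ with $f$ smooth.

By a finite partition of unity, \eqref{eq:division} can thus be solved with $q$
replaced by $\Theta q$, for any $\Theta\in C_c^{\infty}(\RR^4)$.
The solution belongs to $\cS^4_1$ and is smooth on $(\RR\setminus\{0\})^4$.

Now fix a dyadic number $L$ much larger than $\beta$, put
$\varphi_j=\varphi(\xi_j/L)$, and expand
$q=q\prod_j(\varphi_j+(1-\varphi_j))$.
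The terms with at most one factor $1-\varphi_j$ have compact support,
and the term with four such factors is zero. Two cases remain.

\step{Two large frequencies:}
Consider $q\varphi_1\varphi_2(1-\varphi_3)(1-\varphi_4)$, and write
$1-\varphi_3=\sum_{\nu>L}\psi(\xi_3/\nu)$.
Each piece has compact support, so it suffices to treat large $\nu$.
The piece is then $q_0\,\psi(\xi_3/\nu)$, where
$$
q_0=\{G(\xi_1,\sigma)+G(\xi_2,\sigma)\}\varphi_1\varphi_2 .
$$
This is a $C_c^{\infty}$ function of $(\xi_1,s_1,s_2)$ that vanishes for
$s_1=s_2=0$. Write $q_0=s_1q_1+s_2q_2$ with $C_c^{\infty}$ functions $q_1,q_2$ of
the same variables, and multiply \eqref{eq:bf} by $\psi(\xi_3/\nu)$.
On the support, $c_1$ agrees with a fixed element of $\cW$.
By \eqref{eq:c}, $\nu^{\alpha}/c_2$ agrees there with a fixed $C_c^{\infty}$
function of $(\xi_3/\nu,s_2/\nu)$. Therefore
$(c_1-c_2)^{-1}=-\sum_{n\geqslant0}c_1^nc_2^{-n-1}$ agrees there with an element
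of $\cW$ of norm $O(\nu^{-\alpha})$.
The resulting symbols satisfy $\nu^{\alpha}b,f\in\cS^4_{\nu}$.

\step{Three large frequencies:}
After relabeling, the pieces are
$$
\widetilde q=G(\xi_1,\sigma)\psi(\xi_2/\mu)\psi(\xi_3/\mu')\psi(\xi_4/\nu),
\qquad L<\mu\leqslant\mu'\leqslant\nu,
$$
and they vanish unless $\mu'\sim\nu$. For $0<k\leqslant l$ we have
$$
\omega(k+l)-\omega(k)-\omega(l)
=\int_0^k\bigl(\omega'(l+\tau)-\omega'(\tau)\bigr)d\tau\sim kl^{\alpha}.
$$
On $\supp\widetilde q$ we have $|\xi_2+\xi_3+\xi_4|\leqslant2\beta$, so $\Omega$
differs from $\omega(\xi_2)+\omega(\xi_3)-\omega(\xi_2+\xi_3)$ by
$O(\beta\nu^{\alpha})$. Hence $|\Omega|\sim\mu\nu^{\alpha}$ if $L$ is large enough.

In the coordinates $(\xi_1,\sigma,\xi_2/\mu,\xi_3/\nu)$, the function
$\widetilde q$ has bounded support and bounded derivatives, and every derivative
of $\Omega$ is $O(\mu\nu^{\alpha})$ on that support.
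This is clear term by term if $\mu\sim\nu$. If $\mu\ll\nu$, it follows from
$\omega(\xi_3)+\omega(\xi_4)=(\sigma-\xi_1-\xi_2)c_2$ and \eqref{eq:c}.
Take $f=0$ and $b=-\widetilde q/\Omega$.
By (W1), $\|b\|_{\cW}\lesssim\mu^{-1}\nu^{-\alpha}$.
The sum over $\mu$ and $\mu'$ belongs to $\nu^{-\alpha}\cS^4_{\nu}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:law}]
Take $b,f$ from Lemma~\ref{lemma:division}.
Since $\p_tu=-i\omega(D)u-\p_x(u^3)$, we have
\begin{align*}
\p_tM^{(2)}+\p_xF^{(2)}&=-i\la\Lambda(q(\cdot/\la)),\\
\p_tM^{(4)}+\p_xF^{(4)}&=-i\la\Lambda((\Omega b-\sigma f)(\cdot/\la))+R,
\end{align*}
where $R$ is the sum of the four terms obtained from $M^{(4)}$ by replacing one
argument $u$ by $-\p_x(u^3)$.
By \eqref{eq:division}, $\p_tM+\p_xF=R$.
The series converge in $C^1([0,T];W^{1,1})$, because $u$ is smooth and each
$\cQ^4_{\nu}$ contains two factors of frequency comparable to $\nu$.

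The first two bounds in \eqref{eq:lawbounds} follow from \eqref{eq:form} and
\eqref{eq:Q24}.
The term $\nu^{-\alpha}\cQ^4_{\nu}$ contributes $\nu^{1-\alpha}\Lambda(g)$ to $R$,
where $g$ is a symbol on $\RR^6$ with $\|g\|_{\cW}\lesssim1$.
On $\supp g$ we have $|\sigma|\lesssim\nu$, and two variables have modulus
$\gtrsim\nu$. So the two largest moduli are comparable.
With $\Pi_{\rho}=\prod_j\varphi(\xi_j/\rho)$, the partition
$1=\Pi_{\nu}+\sum_{\rho>\nu}(\Pi_{\rho}-\Pi_{\rho/2})$ now gives
$\Lambda(g)=\sum_{\rho\geqslant\nu}\cQ^6_{\rho}$.
By \eqref{eq:Q68} and $1-\alpha<1/2$,
$$
\|R\|_{L^1}\lesssim\sum_{\nu\geqslant\la}\nu^{1-\alpha}
\sum_{\rho\geqslant\nu}(\la/\rho)^{1/2}Y^*_{\la}
\lesssim\la^{1-\alpha}Y^*_{\la}.
$$

To prove \eqref{eq:diag}, restrict \eqref{eq:division} to the line
$\xi=(\zeta,\zeta,-\zeta,-\zeta)+\theta(1,1,1,1)$.
For small $\theta$ we have $\sigma=4\theta$,
$\Omega=4\omega'(\zeta)\theta+O(\theta^2)$ and
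\begin{align*}
q&=\tfrac12(3\theta-\zeta)\,m(\zeta+\theta,3\theta-\zeta)
+\tfrac12(3\theta+\zeta)\,m(\zeta+3\theta,\theta-\zeta)\\
&=\bigl(3a(\zeta)+\zeta a'(\zeta)\bigr)\theta+O(\theta^2).
\end{align*}
The terms of first order in $\theta$ give \eqref{eq:diag}.
\end{proof}

\section{Estimates for products of waves with different speeds}
\label{section:weight}
Let $\la_0$ be a dyadic number, to be chosen in Section~\ref{section:proof}.
Constants are independent of $\la_0$ until that choice is made. Put
$$
\ep_0=\ep_{\la_0},\qquad \mathcal Y=\sup_{\la}\la^{2\alpha}Y_{\la}<\infty .
$$
The main purpose of this section is to estimate $Z_{\la}$.

\begin{proposition}
\label{prop:Z}
If $T\leqslant\la_0^{-2}$, then
\begin{alignat}{2}
Y_{\la}&\lesssim\la^{-\alpha}N_{\la}
&\qquad&\text{for }\la\leqslant\la_0,
\label{eq:lowY}\\
Z_{\la}&\lesssim(1+\ep_0^2\mathcal Y)\la^{-\alpha}N^*_{\la}+\ep_0^2Y^*_{\la}
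&\qquad&\text{for all }\la .
\label{eq:Z}
\end{alignat}
\end{proposition}

We first make \eqref{eq:idea} precise.
Suppose that $\p_tM+\p_xF=R$ and $\p_t\tM+\p_x\tF=\tR$, with densities in
$C^1([0,T];L^1_x)$ and fluxes in $C([0,T];W^{1,1})$.
For $\Phi=\int_{-\infty}^x\tM\,dy$ we have
$\p_t\Phi=-\tF+\int_{-\infty}^x\tR\,dy$. Integration by parts gives
$$
\frac{d}{dt}\int\Phi M\,dx=\int(\tM F-\tF M)\,dx
+\int\Bigl(\Phi R+M\int_{-\infty}^x\tR\,dy\Bigr)dx,
$$
and hence
\begin{equation}
\begin{aligned}
\left|\iint(\tM F-\tF M)\right|
&\leqslant\bigl(2\|\tM\|_{L_t^{\infty}L_x^1}+\|\tR\|_{L^1}\bigr)
\|M\|_{L_t^{\infty}L_x^1}\\
&\quad+\|\tM\|_{L_t^{\infty}L_x^1}\|R\|_{L^1}.
\end{aligned}
\label{eq:weight}
\end{equation}

\begin{lemma}
\label{lemma:pair}
Let $(M,F,R)$ be a law at frequency $\la$, and let $(\tM,\tF,\tR)$ be a translate
of a law at frequency $\mu\leqslant\la$. Then
\begin{equation}
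\|\tM^{(4)}F^{(4)}\|_{L^1}+\|\tF^{(4)}M^{(4)}\|_{L^1}
\lesssim\ep_{\mu}^2\log(2\la/\mu)\,Y^*_{\la},
\label{eq:octic}
\end{equation}
\begin{equation}
\left|\iint\bigl(\tM^{(2)}F^{(2)}-\tF^{(2)}M^{(2)}\bigr)\right|
\lesssim(\mu^{-\alpha}+\mu^{1-\alpha}Y^*_{\mu})N^*_{\la}
+(\la/\mu)^{\alpha}Y^*_{\la}.
\label{eq:pair}
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{eq:form} and \eqref{eq:Q68}.
In \eqref{eq:octic}, a term of frequency $\nu$ in the density and a term of
frequency $\nu'$ in the flux satisfy $\max\{\nu,\nu'\}\geqslant\la$.
Their product is bounded in $L^1$ by
$C\ep_{\nu}^2\min\{1,(\la/\nu')^{1/2}\}Y^*_{\la}$.
Summing over $\nu,\nu'\geqslant\mu$ proves \eqref{eq:octic}.
For the sextic terms we obtain
\begin{gather*}
\|\tM^{(2)}F^{(4)}\|_{L^1}+\|\tF^{(2)}M^{(4)}\|_{L^1}\lesssim Y^*_{\la},\\
\|\tM^{(4)}F^{(2)}\|_{L^1}\lesssim(\la/\mu)^{\alpha}Y^*_{\la},\qquad
\|\tF^{(4)}M^{(2)}\|_{L^1}\lesssim\log(2\la/\mu)Y^*_{\la}.
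\end{gather*}
By \eqref{eq:lawbounds} and \eqref{eq:Nstar}, the right side of
\eqref{eq:weight} is bounded by a constant times
$(\mu^{-\alpha}+\mu^{1-\alpha}Y^*_{\mu})N^*_{\la}
+\mu^{-\alpha}\la^{1-\alpha}Y^*_{\la}$.
Since $1-\alpha<\alpha$, this proves \eqref{eq:pair}.
\end{proof}

To extract a positive term from \eqref{eq:pair}, we use cutoffs on which the group
velocity is almost constant. A real function $\chi\in C_c^{\infty}$ is called
\emph{$\eta$-narrow at $\zeta>0$} if it is supported in $[0.9\zeta,1.1\zeta]$ and
$c-\omega'(\zeta)$ agrees on $\supp\chi\times(-\supp\chi)$ with an element of
$\cW$ of norm at most $\eta$.
Since $c(\zeta,-\zeta)=\omega'(\zeta)$, (W2) shows that every real cutoff supported
close enough to $\zeta$ has this property.

For such $\chi$, put $v=\chi(D/\la)u$. The law of the admissible symbol
$\chi(\xi_1)\chi(-\xi_2)$ will be called the \emph{mass law of $v$}. It satisfies
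\begin{equation}
M^{(2)}=|v|^2,\qquad
F^{(2)}=\la^{\alpha}\Bigl(\omega'(\zeta)|v|^2
+\int v^{y_1}\overline{v^{y_2}}\,d\kappa(y)\Bigr),
\label{eq:narrow}
\end{equation}
where $\kappa$ has total variation at most $\eta$.
For any function $w$, the Cauchy--Schwarz inequality gives
\begin{equation}
\iint|w|^2\left|\int v^{y_1}\overline{v^{y_2}}\,d\kappa(y)\right|
\leqslant\eta\sup_h\iint|w^h|^2|v|^2 .
\label{eq:CS}
\end{equation}

\begin{lemma}
\label{lemma:transversal}
Let $\zeta_1\ne\zeta_2$ be positive. There are real cutoffs $\chi_j$, equal to $1$
near $\zeta_j$, such that $v_j=\chi_j(D/\la)u$ satisfy, for all $\la$,
$$
\sup_h\iint|v_1^h|^2|v_2|^2\lesssim
\la^{-\alpha}\bigl(\la^{-\alpha}N^*_{\la}+Y^*_{\la}\bigr).
$$
\end{lemma}

\begin{proof}
Let $\eta=|\omega'(\zeta_1)-\omega'(\zeta_2)|/4$, and take $\chi_j$ to be
$\eta$-narrow at $\zeta_j$. Denote the integral by $X(h)$ and its supremum,
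which is finite, by $X$.
Apply \eqref{eq:pair} with $\mu=\la$ to the mass laws of $v_1^h$ and $v_2$.
By \eqref{eq:narrow} and \eqref{eq:CS}, the left side is at least
$\la^{\alpha}(4\eta X(h)-2\eta X)$.
By \eqref{eq:Nstar}, the right side is at most
$C(\la^{-\alpha}N^*_{\la}+Y^*_{\la})$. Take the supremum over $h$.
\end{proof}

By compactness and a partition of unity, we can fix a finite decomposition
$\psi=\sum_j\chi_j$ on $(0,\infty)$, in which $|\chi_j|\leqslant|\psi|$ and
$\chi_j$ is $\frac14$-narrow at a point $\zeta_j\in[1/2,2]$.
Note that $1\leqslant\omega'(\zeta_j)\leqslant4$. For $\la\geqslant2$,
\begin{equation}
u_{\la}=2\Re\sum_jv_{\la,j},\qquad v_{\la,j}=\chi_j(D/\la)u,\qquad
\sum_j\|v_{\la,j}\|_{L_x^2}^2\sim\|u_{\la}\|_{L_x^2}^2 .
\label{eq:pieces}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
By \eqref{eq:bern}, $Y_{\la}\lesssim T\la^{2-2\alpha}N_{\la}$.
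This gives \eqref{eq:lowY}, and also \eqref{eq:Z} for $\la\leqslant\la_0$.
Let $\la>\la_0$ and $\mu\leqslant\la/512$, and put
$X_{\mu}=\sup_h\iint(u_{\mu}^h)^2u_{\la}^2$.
Minkowski's inequality in $L^4(u_{\la}^2\,dx\,dt)$ and \eqref{eq:bern} give
\begin{equation}
Z_{\la}^{1/4}\lesssim\sum_{\mu\leqslant\la/512}(\mu^{1-\alpha}X_{\mu})^{1/4}.
\label{eq:mink}
\end{equation}

\step{The case $\mu>\la_0$:}
Let $X(h)=\iint|v^h_{\mu,k}|^2|v_{\la,j}|^2$ and $X=\sup_hX(h)$.
Apply \eqref{eq:pair} to the mass laws of these two functions.
By \eqref{eq:narrow} and \eqref{eq:CS}, its left side is at least
$$
\la^{\alpha}\bigl(X(h)-\tfrac14X\bigr)-5\mu^{\alpha}X
\geqslant\la^{\alpha}\bigl(X(h)-\tfrac12X\bigr),
$$
because $512^{\alpha}>20$. By \eqref{eq:env},
$\mu Y^*_{\mu}\lesssim\ep_{\mu}^2\mathcal Y\leqslant\ep_0^2\mathcal Y$.
Taking the supremum over $h$ and summing over $j,k$, we find
\begin{equation}
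\mu^{1-\alpha}X_{\mu}\lesssim\ep_{\mu}^2
\left\{(1+\ep_0^2\mathcal Y)\la^{-\alpha}N^*_{\la}+Y^*_{\la}\right\}.
\label{eq:Xhigh}
\end{equation}

\step{The case $\mu\leqslant\la_0$:}
Here the weight needs no correction. Take $\tM=(u^h_{\mu})^2$, $\tF=0$ and
$\tR=\p_t\tM$. Since $H^{\alpha/2}\subset L^3_x$, the equation and Bernstein's
inequality give $\|\p_tu_{\mu}\|_{L_x^2}\lesssim\mu^{3/2}$. Hence
$$
\|\tM\|_{L_t^{\infty}L_x^1}+\|\tR\|_{L^1}
\lesssim\mu^{-\alpha}+T\mu^{(3-\alpha)/2}\lesssim\mu^{-\alpha}.
$$
Let $(M,F,R)$ be the mass law of $v_{\la,j}$.
Then $\|\tM F^{(4)}\|_{L^1}\lesssim Y^*_{\la}$ by \eqref{eq:Q68}.
Using \eqref{eq:weight}, and \eqref{eq:narrow}-\eqref{eq:CS} as before, we get
$\la^{\alpha}X_{\mu}\lesssim
\mu^{-\alpha}(N^*_{\la}+\la^{1-\alpha}Y^*_{\la})+Y^*_{\la}$.
That is,
\begin{equation}
\mu^{1-\alpha}X_{\mu}\lesssim\ep_{\mu}^2\la^{-\alpha}N^*_{\la}
+\left\{\ep_{\mu}^2+(\mu/\la)^{1-\alpha}\right\}\ep_{\la}^2Y^*_{\la}.
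\label{eq:Xlow}
\end{equation}

Insert \eqref{eq:Xhigh} and \eqref{eq:Xlow} into \eqref{eq:mink}.
The sums are geometric, with $\sum_{\mu}\ep_{\mu}^{1/2}\lesssim1$ and
$\sum_{\mu>\la_0}\ep_{\mu}^{1/2}\lesssim\ep_0^{1/2}$.
As $\ep_{\la}\leqslant\ep_0$, we obtain \eqref{eq:Z}.
\end{proof}

\section{Estimate for a single frequency block in $L^6$}
\label{section:L6}
This section deals with $S_{\la}$. No restriction on $T$ is needed.

\begin{proposition}
\label{prop:S}
For every $\delta>0$ there is $C_{\delta}$ such that, for all $\la$,
\begin{equation}
S_{\la}\leqslant\delta Y^*_{\la}
+C_{\delta}\left(\la^{-\alpha}N^*_{\la}+Z^*_{\la}+\ep_{\la}Y^*_{\la}\right).
\label{eq:S}
\end{equation}
\end{proposition}

\begin{proof}
It suffices to obtain $C\delta Y^*_{\la}$ as the first term, with $C$ independent
of $\delta$. Since $S_{\la}\leqslant Y^*_{\la}$, we may also assume that $\la$
exceeds any given constant depending on $\delta$.

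Fix $j$. Take a real $\phi\in C_c^{\infty}$ supported in
$[0.8\zeta_j,1.2\zeta_j]$ and equal to $1$ on $\supp\chi_j$, and put
$w=\phi^2(D/\la)u$. Then $\|v_{\la,j}\|_{L^6}\lesssim\|w\|_{L^6}$.
By \eqref{eq:pieces}, it is enough to estimate $\iint|w|^6$.

Let $\chi(\zeta)=\zeta^{-1/4}\phi(\zeta)^3$ and $v=\chi(D/\la)u$.
Let $(\tM,\tF,\tR)$ and $(M,F,R)$ be the laws at frequency $\la$ of
$$
\widetilde m=\chi(\xi_1)\chi(-\xi_2)\qquad\text{and}\qquad
m=\tfrac12(\xi_1-\xi_2)\widetilde m ,
$$
respectively. Thus $\tM^{(2)}=|v|^2$ and
$M^{(2)}=\la^{-1}\Im(\overline v\,\p_xv)$.
Write $\tM F-\tF M=J_4+J_6+J_8$, where $J_k$ has degree $k$ in $u$.
From \eqref{eq:weight}, \eqref{eq:lawbounds}, \eqref{eq:Nstar} and
\eqref{eq:octic},
\begin{equation}
\left|\iint(J_4+J_6)\right|
\lesssim\la^{-\alpha}N^*_{\la}+\ep_{\la}^2Y^*_{\la}.
\label{eq:J46}
\end{equation}

\step{The quartic term is nonnegative:}
In $\int J_4\,dx$, put the density on the first pair of variables and the flux on
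the second, and symmetrize in the two pairs. We obtain the integral over
$\{\sigma=0\}$ of
$\widehat v(\xi_1)\overline{\widehat v(-\xi_2)}\,
\widehat v(\xi_3)\overline{\widehat v(-\xi_4)}$
against a positive multiple of
$$
\tfrac12\bigl\{(\xi_1-\xi_2)-(\xi_3-\xi_4)\bigr\}
\bigl\{c(\xi_1,\xi_2)-c(\xi_3,\xi_4)\bigr\}.
$$
In the parametrization $\xi=(k+z,-l-z,l,-k)$, this symbol equals
$$
z^2\int_0^1\frac{\omega'(k+\theta z)-\omega'(l+\theta z)}{k-l}\,d\theta ,
$$
and the product of Fourier transforms is $g_z(k)\overline{g_z(l)}$, where
$g_z(k)=\widehat v(k+z)\overline{\widehat v(k)}$.
On its support, $k+\theta z$ and $l+\theta z$ lie in a compact subset of
$(0,\infty)$. For $0<\alpha<1$ and $k,l>0$ there is the classical formula
$$
\frac{k^{\alpha}-l^{\alpha}}{k-l}
=\frac{\sin\pi\alpha}{\pi}\int_0^{\infty}
\frac{\tau^{\alpha}\,d\tau}{(k+\tau)(l+\tau)} .
$$
Consequently, with a constant $C_{\alpha}>0$,
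\begin{equation}
\int J_4\,dx=\frac{C_{\alpha}}{\la}\int_{\RR}\int_0^1\!\!\int_0^{\infty}
z^2\tau^{\alpha}\left|\int\frac{g_z(k)\,dk}{k+\theta z+\tau}\right|^2
d\tau\,d\theta\,dz\geqslant0 .
\label{eq:J4}
\end{equation}

\step{The sextic symbol on the diagonal:}
We have
$$
J_6=\bigl(\tM^{(2)}F^{(4)}-\tF^{(2)}M^{(4)}\bigr)
-\bigl(M^{(2)}\tF^{(4)}-F^{(2)}\tM^{(4)}\bigr).
$$
By Proposition~\ref{prop:law},
$$
J_6-\tfrac32|w|^6=\Lambda(d(\cdot/\la)),\qquad d=\sum_{\nu}d_{\nu},
$$
where the $d_{\nu}\in\cS^6_{\nu}$ are symmetric, independent of $\la$, and smooth
on $(\RR\setminus\{0\})^6$. On the support of each $d_{\nu}$, some $|\xi_i|$
belongs to $\supp\phi$.

Let $\Gamma$ be the union of the ten lines spanned by the permutations of
$(1,1,1,-1,-1,-1)$. We claim that $d=0$ on $\Gamma$.
For $\zeta>0$, the number $20\,d(\zeta,\zeta,\zeta,-\zeta,-\zeta,-\zeta)$ is the
constant Fourier coefficient of the form with symbol $d$, evaluated on the plane
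wave $e^{i\zeta x}+e^{-i\zeta x}$. So take $\la=1$ and put $a=\chi^2$.
On this wave, $\tM^{(2)},\tF^{(2)},M^{(2)},F^{(2)}$ are the constants
$a,\ \omega'a,\ \zeta a,\ \omega'\zeta a$.
The constant coefficient of a symmetric quartic form is six times its symbol at
$(\zeta,\zeta,-\zeta,-\zeta)$.
By \eqref{eq:diag}, applied to $m$ and to $\widetilde m$, the constant coefficient
of $J_6$ is
$$
\tfrac32a\bigl\{3\zeta a+\zeta(\zeta a)'\bigr\}
-\tfrac32\zeta a\bigl\{3a+\zeta a'\bigr\}
=\tfrac32\zeta a^2=\tfrac32\phi(\zeta)^{12}.
$$
This is also the value of $\frac32|w|^6$, which proves the claim.

By \eqref{eq:J46} and \eqref{eq:J4},
\begin{equation}
\frac32\iint|w|^6\leqslant
C\bigl(\la^{-\alpha}N^*_{\la}+\ep_{\la}^2Y^*_{\la}\bigr)
+\left|\iint\Lambda(d(\cdot/\la))\right|.
\label{eq:w6}
\end{equation}
To estimate the last term, we split $d$ into four parts.

\step{Very high frequencies:}
By \eqref{eq:Q68}, $\sum_{\nu>K}d_{\nu}$ contributes at most
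$CK^{-1/2}Y^*_{\la}$. Choose $K$ so that this is at most $\delta Y^*_{\la}$.
Since some $|\xi_i|$ lies in $\supp\phi$, each $d_{\nu}$ with large $\nu$ vanishes
on $\Gamma$. After enlarging $K$, the symbol $d^{(1)}=\sum_{\nu\leqslant K}d_{\nu}$
therefore vanishes on $\Gamma$. It belongs to $\cS^6_1$, with a constant
depending on $\delta$. From here on, implicit constants may depend on $\delta$.

\step{Very low frequencies:}
Let $\eta_1$ be a small negative power of $2$, and put
$$
d^{(2)}=d^{(1)}\prod_{i=1}^6\bigl(1-\varphi(\xi_i/\eta_1)\bigr).
$$
Each term of the expansion of $d^{(1)}-d^{(2)}$ gives a form with at least one
argument $u_{\leqslant\eta_1\la}$. For small $\eta_1$, the two large frequencies
occur among the other five arguments.
As in \eqref{eq:pointwise}, the form is bounded by a finite sum of averages of
$$
|u^{y_1}_{\leqslant\eta_1\la}|\,|u^{y_2}_{\leqslant C\la}|^3\,|u^{y_3}_{\rho}|^2,
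\qquad \la/C\leqslant\rho\leqslant C\la,
$$
where $C$ is dyadic and independent of $\eta_1$. Fix $\eta_1\leqslant1/(512C)$.
By H\"older's inequality and \eqref{eq:basic}, the contribution of
$d^{(1)}-d^{(2)}$ is at most
$$
C_{\delta}(Z^*_{\la})^{1/4}(Y^*_{\la})^{3/4}
\leqslant\delta Y^*_{\la}+C'_{\delta}Z^*_{\la}.
$$

\step{A neighborhood of the diagonal:}
The symbol $d^{(2)}$ belongs to $C_c^{\infty}((\RR\setminus\{0\})^6)$ and vanishes
on $\Gamma$. Put
$$
d^{(3)}=d^{(2)}-\sum_{\ell}d^{(2)}\varphi(\dist(\cdot,\ell)/\eta_2),
$$
where $\ell$ runs over the ten lines. By (W2) and \eqref{eq:Q68}, the subtracted
terms contribute at most $C_{\delta}\eta_2Y^*_{\la}$.
Fix $\eta_2$ so small that this is at most $\delta Y^*_{\la}$ and that the ten
terms have disjoint supports. This is possible since the lines meet only at the
origin. Then $d^{(3)}$ vanishes near $\Gamma$.

\step{Different speeds:}
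If $\sigma=0$ and all $|\xi_i|$ are equal, then $\xi\in\Gamma$.
So at each point of $\supp d^{(3)}$, either $\sigma\ne0$, or two of the $|\xi_i|$
are distinct positive numbers. Split $d^{(3)}$ by a finite partition of unity
subordinate to small neighborhoods of these points.
A piece supported in $\{\sigma\ne0\}$ has integral zero.
In any other piece we may replace two arguments $u$ by the functions $v_1,v_2$ of
Lemma~\ref{lemma:transversal} or by their conjugates, and the remaining four by
$U=\sum_{\rho\sim\la}u_{\rho}$.
By Lemma~\ref{lemma:transversal} and \eqref{eq:bern}, its contribution is at most
a constant times
\begin{align*}
\sup_h\|v_1^hv_2\|_{L^2}\|U\|_{L^{\infty}}\|U\|_{L^6}^3
&\lesssim\ep_{\la}\bigl(\la^{-\alpha}N^*_{\la}+Y^*_{\la}\bigr)^{1/2}
(Y^*_{\la})^{1/2}\\
&\leqslant\la^{-\alpha}N^*_{\la}+\ep_{\la}Y^*_{\la}.
\end{align*}
Inserting the four contributions into \eqref{eq:w6} proves \eqref{eq:S}.
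\end{proof}

\section{Proof of Theorem~\ref{theorem:main}}
\label{section:proof}
We first combine the estimates of the last three sections.

\begin{proposition}
\label{prop:apriori}
Let $r>1/4$ and $E>0$. There are $T_0,C>0$, depending only on $\alpha,r,E$, such
that every real solution $u\in C([0,T];H^{\infty})$ of \eqref{eq:pde} with
$T\leqslant T_0$ and \eqref{eq:E} satisfies
\begin{equation}
\sum_{\la}\la^{2r}\left(N_{\la}+\la^{\alpha}Y_{\la}\right)
\leqslant C\|u(0)\|_{H^r}^2 .
\label{eq:apriori}
\end{equation}
\end{proposition}

\begin{proof}
Let $T_0=\la_0^{-2}$. Let $\|a\|$ stand for either of the norms
$\sup_{\la}\la^{2\alpha}a_{\la}$ and $\sum_{\la}\la^{2r+\alpha}a_{\la}$, and let
$n$ be the same norm of the sequence $(\la^{-\alpha}N_{\la})$.
All the norms below are finite. By \eqref{eq:Z} and \eqref{eq:env},
$$
\|Z\|\leqslant C(1+\ep_0^2\mathcal Y)n+C\ep_0^2\|Y\|.
$$
Using \eqref{eq:lowY} for $\la\leqslant\la_0$ and \eqref{eq:S} for $\la>\la_0$,
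$$
\|S\|\leqslant C\delta\|Y\|+C_{\delta}\bigl(n+\|Z\|+\ep_0\|Y\|\bigr).
$$
Hence
$$
\|Y\|\leqslant C_{\delta}(1+\ep_0^2\mathcal Y)n+(C\delta+C_{\delta}\ep_0)\|Y\|.
$$
Fix $\delta$ with $C\delta\leqslant1/4$.
Since $\alpha>1/2$, we have $\ep_0\to0$ as $\la_0\to\infty$.
For all large $\la_0$ it follows that
$\|Y\|\leqslant C(1+\ep_0^2\mathcal Y)n$, with $C$ independent of $\la_0$.

For the first norm, $\|Y\|=\mathcal Y$, and $n\lesssim1$ by \eqref{eq:bern}.
Thus $\mathcal Y\lesssim1$ for large $\la_0$. The second norm then gives
\begin{equation}
\sum_{\la}\la^{2r+\alpha}Y_{\la}\lesssim\sum_{\la}\la^{2r}N_{\la},
\label{eq:YN}
\end{equation}
again with a constant independent of $\la_0$.

Integrate the mass law of $v_{\la,j}$ over $[0,t]\times\RR$ and sum over $j$.
By \eqref{eq:lawbounds} and \eqref{eq:pieces},
$$
N_{\la}\lesssim\|u_{\la}(0)\|_{L_x^2}^2
+\ep_{\la}^2\bigl(N^*_{\la}+\la^{\alpha}Y^*_{\la}\bigr)
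\qquad(\la\geqslant2).
$$
We use this for $\la>\la_0$, and conservation of mass for $\la\leqslant\la_0$.
With \eqref{eq:env} and \eqref{eq:YN}, the result is
$$
\sum_{\la}\la^{2r}N_{\la}\leqslant C\la_0^{2r}\|u(0)\|_{H^r}^2
+C\ep_0^2\sum_{\la}\la^{2r}N_{\la}.
$$
Now fix $\la_0$ so large that also $C\ep_0^2\leqslant1/2$.
This and \eqref{eq:YN} give \eqref{eq:apriori}.
\end{proof}

The other ingredient is the classical local theory.

\begin{proposition}
\label{prop:local}
Let $0<\alpha<1$, $s>3/2$ and $B>0$. There is $\tau>0$ such that, for real $u_0$
with $\|u_0\|_{H^s}\leqslant B$, the problem \eqref{eq:pde}-\eqref{eq:data} has a
solution $u\in C([-\tau,\tau];H^s)$, which depends continuously on $u_0$.
If $u_0\in H^{\infty}$, then $u\in C([-\tau,\tau];H^{\infty})$.
On any time interval, solutions that are continuous in $H^s$ are unique.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
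The symmetry $u(t,x)\mapsto u(-t,-x)$ reduces the proof to $t\geqslant0$.

\step{The polynomial bound for smooth solutions:}
Let $u\in C([0,t_1];H^{\infty})$ be a solution.
By \eqref{eq:cons} and $H^{\alpha/2}\subset L^4_x$, the bound \eqref{eq:E} holds
on $[0,t_1]$, with $E$ depending only on $\alpha$ and an upper bound for
$\|u_0\|_{H^{\alpha/2}}$.
Put $r=s-\alpha+1/2$, so that $1<r<s$.
Let $M_{\la,j}$ be the density in the mass law of $v_{\la,j}$, and define
$$
\mathcal E(t)=\|u(t)\|_{L_x^2}^2
+\sum_{\la\geqslant2}\sum_j\la^{2s}\Re\int M_{\la,j}(t,x)\,dx .
$$
Its quadratic part $\mathcal E^{(2)}(t)$ is comparable to $\|u(t)\|_{H^s}^2$,
by \eqref{eq:pieces}.
Observe that $\la^{2s}\ep_{\la}^2=\la^{2r}$ and
$\la^{2s+1-\alpha}=\la^{2r+\alpha}$.
On any interval $[t_0,t_0+T]\subset[0,t_1]$ with $T\leqslant T_0$, the estimates
\eqref{eq:lawbounds}, \eqref{eq:env} and \eqref{eq:apriori} therefore give
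$$
|\mathcal E(t)-\mathcal E^{(2)}(t)|+|\mathcal E(t)-\mathcal E(t_0)|
\lesssim\|u(t_0)\|_{H^r}^2 .
$$
We iterate this in the manner of \cite{Bourgain}.
Let $B=\sup_{[0,t_1]}\|u\|_{H^s}$.
Interpolation with \eqref{eq:E} gives $\|u\|_{H^r}\lesssim B^{1-\theta}$, where
$\theta=(2\alpha-1)/(2s-\alpha)$.
Adding the increments of $\mathcal E$ over at most $1+t_1/T_0$ intervals,
we obtain
$$
B^2\lesssim\|u_0\|_{H^s}^2+(1+t_1)B^{2-2\theta}.
$$
By Young's inequality, $B\lesssim\|u_0\|_{H^s}+(1+t_1)^{1/(2\theta)}$.
This is \eqref{eq:growth}.

\step{Global existence and uniqueness:}
For $u_0\in H^{\infty}$, the bound just proved lets us apply
Proposition~\ref{prop:local} repeatedly, with a fixed time step on each bounded
interval. So the solution is global and smooth.

For $u_0\in H^s$, take $u_{0,k}\in H^{\infty}$ converging to $u_0$ in $H^s$, and
fix $T>0$. By \eqref{eq:growth}, the corresponding solutions are bounded in
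$C([0,T];H^s)$ by some $B$.
Apply Proposition~\ref{prop:local} with this $B$ on consecutive intervals of length
$\tau$. It shows that these solutions converge in $C([0,T];H^s)$ to a solution
with data $u_0$. The limit satisfies \eqref{eq:growth}, and it is unique by
Proposition~\ref{prop:local}. This proves (i) and (iii).

\step{Continuous dependence:}
By (iii), the argument of the last paragraph applies to every convergent sequence
of data in $H^s$. This proves (ii).
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:local}}
The argument is the standard one of Bona and Smith \cite{BS}, and we include it
for completeness. Put $\langle D\rangle=(1+D^2)^{1/2}$.
The operator $\p_x|D|^{\alpha}$ is skew-adjoint and commutes with
$\langle D\rangle$, so it does not enter the energy estimates.
For $k>0$ we use the inequalities of Kato and Ponce \cite{KP},
\begin{align*}
\|[\langle D\rangle^k,g]h\|_{L^2_x}
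&\lesssim\|\p_xg\|_{L_x^{\infty}}\|h\|_{H^{k-1}}
+\|g\|_{H^k}\|h\|_{L_x^{\infty}},\\
\|gh\|_{H^k}
&\lesssim\|g\|_{L_x^{\infty}}\|h\|_{H^k}+\|g\|_{H^k}\|h\|_{L_x^{\infty}}.
\end{align*}
For smooth solutions and $k\geqslant s$, they give
\begin{equation}
\frac{d}{dt}\|u\|_{H^k}^2\leqslant C_k\|u\|_{H^s}^2\|u\|_{H^k}^2 .
\label{eq:A1}
\end{equation}
The difference $w=u-\widetilde u$ of two solutions satisfies
$$
\p_tw+\p_x|D|^{\alpha}w+3u^2\p_xw+3(u+\widetilde u)w\,\p_x\widetilde u=0 .
$$
Hence, with $C$ depending on the $H^s$-norms of $u$ and $\widetilde u$,
\begin{align}
\frac{d}{dt}\|w\|_{L^2_x}^2&\leqslant C\|w\|_{L^2_x}^2,
\label{eq:A2}\\
\frac{d}{dt}\|w\|_{H^s}^2&\leqslant C\|w\|_{H^s}^2
+C\|w\|_{L_x^{\infty}}^2\|\widetilde u\|_{H^{s+1}}^2 .
\label{eq:A3}
\end{align}
Estimate \eqref{eq:A2} is valid for solutions that are only continuous in $H^s$,
since then $\p_tw\in H^{s-2}\subset H^{-s}$. It proves uniqueness.

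Let $u_0\in H^{\infty}$. Add the term $\eta\p_x^2u$, $\eta>0$, to the right side
of \eqref{eq:pde}, and solve the resulting equation by contraction.
Estimate \eqref{eq:A1} holds uniformly in $\eta$. So these solutions exist on an
interval $[0,\tau]$ depending only on $s$ and $B$, and they are bounded there in
every $H^k$. For two values $\eta,\eta'$, \eqref{eq:A2} holds with an error
$O(\eta+\eta')$. By interpolation, the solutions converge in every
$C([0,\tau];H^k)$ as $\eta\downarrow0$, and the limit solves \eqref{eq:pde}.

For $u_0\in H^s$, let $u^{(\la)}$ be the smooth solution with data
$\varphi(D/\la)u_0$. For $\mu\geqslant\la$, \eqref{eq:A1} and \eqref{eq:A2} give
$\|u^{(\la)}\|_{H^{s+1}}\lesssim\la$ and
$\|u^{(\mu)}-u^{(\la)}\|_{L^2_x}\lesssim\la^{-s}$ on $[0,\tau]$.
Interpolation gives
$\|u^{(\mu)}-u^{(\la)}\|_{L_x^{\infty}}\lesssim\la^{1/2-s}$.
By \eqref{eq:A3},
$$
\|u^{(\mu)}-u^{(\la)}\|_{C([0,\tau];H^s)}
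\lesssim\|(\varphi(D/\mu)-\varphi(D/\la))u_0\|_{H^s}+\la^{3/2-s}.
$$
Thus $u^{(\la)}$ converges to a solution, uniformly for $u_0$ in compact sets.
For fixed $\la$, the map $u_0\mapsto u^{(\la)}$ is continuous into
$C([0,\tau];H^s)$, by \eqref{eq:A2} and interpolation. So the limit is continuous
in $u_0$. Negative times follow by symmetry. \qed

\end{document}
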